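\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\fW}{{}^{\mathrm{f}}W}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Kb}{K^{\mathrm{b}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
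\newcommand{\oHom}{\overline{\Hom}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Rickard's conjecture on blocks of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. We prove that if two weights have the same stabilizer in the affine Weyl group, then the corresponding blocks of $G$-modules are derived equivalent, with the expected effect on Weyl characters. This was conjectured by Rickard for $p$ larger than the Coxeter number, and proved by Chuang--Rouquier for general linear groups. Our proof covers all types and all primes, and also gives equivalences of homotopy categories.
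\end{abstract}

\maketitle

\section{Introduction}

\subsection{Derived equivalences between blocks}
\label{ss:intro}

Let $G$ be a connected reductive group over an algebraically closed field $\K$ of characteristic $p>0$. Denote by $\bX$ its weight lattice, by $R$ its root system, by $\Wf$ its Weyl group, and by $\rho$ the half-sum of the positive roots. The affine Weyl group $W=\Wf\ltimes\Z R$ acts on $\bX$ by the ``dot action''
\[
(t_\beta v)\bullet\nu=v(\nu+\rho)-\rho+p\beta \qquad (v\in\Wf,\ \beta\in\Z R).
\]
For $\lambda\in\bX$, let $\Rep_\lambda$ be the category of finite-dimensional rational $G$-modules whose composition factors have highest weights in $W\bullet\lambda$. By the linkage principle, $\Rep(G)$ is the direct sum of these categories over the $W$-orbits. We call them blocks, although some of them are decomposable. The Grothendieck group of $\Rep_\lambda$ is spanned by the Weyl characters $\chi(x\bullet\lambda)$ for $x\in W$, where $\chi(\nu)=\sum_i(-1)^i[H^i(\nu)]$; see~\cite[Chap.~II.5--II.7]{jantzen}.

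By Jantzen's translation principle, $\Rep_\lambda$ and $\Rep_\mu$ are equivalent if $\lambda$ and $\mu$ lie in the same facet. If they only have the same stabilizer in $W$, the rule $\chi(x\bullet\lambda)\mapsto\chi(x\bullet\mu)$ is still an isomorphism of Grothendieck groups, but it can send the class of a module to a virtual class. Rickard conjectured in~\cite[Conjecture~4.1]{rickard} that this isomorphism comes from a derived equivalence, assuming that $G$ has simply connected derived subgroup and that $p$ exceeds the Coxeter number $h$; see also~\cite[\S7.5]{cr}. We prove the conjecture without these assumptions.

\begin{thm}
\label{thm:main}
Let $\lambda,\mu\in\bX$ have the same stabilizer in $W$. There is a bounded complex $F_{\lambda,\mu}$ of exact functors from $\Rep_\lambda$ to $\Rep_\mu$ which is invertible up to homotopy, its inverse being again a bounded complex of exact functors. It induces equivalences
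\[
\Kb(\Rep_\lambda)\simto\Kb(\Rep_\mu),\qquad \Db(\Rep_\lambda)\simto\Db(\Rep_\mu),
\]
and the latter sends $\chi(x\bullet\lambda)$ to $\chi(x\bullet\mu)$ for all $x\in W$.
\end{thm}

In particular, up to derived equivalence a block depends only on the \emph{conjugacy class} of the stabilizer of its weights.

\subsection{Relation with results of Rickard and Chuang--Rouquier}

To our knowledge, two cases of the conjecture were known. Rickard~\cite{rickard} treated trivial stabilizers (which requires $p\geq h$), using two-term complexes built from wall-crossing functors. Chuang and Rouquier~\cite[\S7.5]{cr} proved Theorem~\ref{thm:main} for $G=\mathrm{GL}_n$ and all $p$, as an application of $\mathfrak{sl}_2$-categorification. Their categorifications come from tensoring with the natural module, and this construction is specific to type $A$.

In general, one would like to move from $\lambda$ to $\mu$ through a chain of adjacent facets. However the facets in such a chain, and the walls between them, need not contain any weight, so that there are no translation functors attached to the individual steps. We use instead categories of sheaves, which exist for every facet. We do not claim that the terms of $F_{\lambda,\mu}$ are direct summands of compositions of translation functors.

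\subsection{Relation with localization and Hecke category actions}

For modules over the Lie algebra of $G$, Bezrukavnikov--Mirkovi\'c--Rumynin~\cite{bmr} described the derived categories of singular blocks in terms of coherent sheaves, under restrictions on $p$. For $G$-modules and $p>h$, the wall-crossing functors on the principal block extend to an action of the affine Hecke category. This was conjectured in~\cite{rw-tilting} and proved in~\cite{br,ciappara}. We will not use these results.

\subsection{Ingredients of the proof}

The link with geometry is a theorem of Riche--Williamson~\cite{rw}, obtained by applying Smith--Treumann theory to the Iwahori--Whittaker model of the Satake category~\cite{bgmrr}. It describes the tilting modules in any block in terms of parity complexes on a partial affine flag variety $\Fl_I$.

We observe that this category can be recovered from the analogous category for the full affine flag variety $\Fl$, together with a coalgebra $C_I$ in the Hecke category. This holds even at torsion primes, because the cohomology of $\Fl$ surjects onto that of a fiber of $\Fl\to\Fl_I$. We then show that if the parabolic subgroups $W_I$ and $W_J$ are conjugate in $W$, the coalgebras $C_I$ and $C_J$ are conjugate under a Rouquier complex. A formal argument turns this into an invertible complex of functors between categories of tilting modules. Finally, the terms of this complex have adjoints on both sides, and this forces them to extend to exact functors.

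\subsection{Applications}

In Section~\ref{sec:applications} we give a composition rule for the complexes $F_{\lambda,\mu}$, and we deduce derived equivalences between finite-dimensional algebras. We also note that for $G$ of type $E_8$ and $p\geq7$, the blocks fall into at most $41$ derived equivalence classes.

\section{Parity complexes on affine flag varieties}
\label{sec:parity}

\subsection{Notation}
\label{ss:notation}

There is a central isogeny $G_{\mathrm{sc}}\times Z\to G$ with $G_{\mathrm{sc}}$ semisimple and simply connected and $Z$ a torus. Restriction identifies each block of $G$ with a block of $G_{\mathrm{sc}}$, compatibly with Weyl characters and stabilizers. So from now on we assume that $G$ is semisimple and simply connected.

Let $A$ be the alcove defined by $0<\langle\nu+\rho,\alpha^\vee\rangle<p$ for all positive roots $\alpha$. The set $S$ of reflections in its walls makes $W$ a Coxeter group, with length function $\ell$. The closure $\overline A$ is a fundamental domain for $W$, and the stabilizer of any of its points is a standard parabolic subgroup $W_I$. The letters $I,J,K$ always denote subsets of $S$ which generate finite subgroups. We write $\fW$ for the set of $x\in W$ which are minimal in $\Wf x$, and $\Tilt_\lambda\subset\Rep_\lambda$ for the subcategory of tilting modules. The indecomposable tilting module of highest weight $\nu$ is denoted $T(\nu)$.

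Choose a prime $q\neq p$ not dividing $|\bX/\Z R|$, an algebraically closed field $\mathbb{F}$ of characteristic $q$, and a finite subfield $\bk\subset\K$ containing a primitive $q$-th root of unity. All sheaves are \'etale $\bk$-sheaves with finite-dimensional support, and Tate twists are ignored. We set $\Hom^\bullet(\cE,\cF)=\bigoplus_n\Hom(\cE,\cF[n])$.

\subsection{Partial affine flag varieties}

Let $H$ be the adjoint group over $\mathbb{F}$ whose Langlands dual is $G$, with a pair of opposite Borel subgroups $B^\pm$. Let $\sG$ be the loop group, in a variable $t$, of the simply connected cover of $H$. We denote by $\sB\subset\sG$ the Iwahori subgroup attached to $B^-$, and by $\sU$ the pro-unipotent radical of the Iwahori subgroup attached to $B^+$. Let $\sP_I\supset\sB$ be the parahoric subgroup of type $I$, and set
\[
\Fl=\sG/\sB,\qquad \Fl_I=\sG/\sP_I.
\]
These ind-varieties are connected. The projection $\pi_I:\Fl\to\Fl_I$ is smooth and projective, of relative dimension $d_I$ say.

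Each $x\in W$ defines a point $\dot x$ of $\Fl_I$. For a complex $\cE$, we write $\cE_x$ for the total cohomology of its stalk at $\dot x$. The $\sB$-orbits on $\Fl_I$ are affine spaces indexed by $W/W_I$, and so are the $\sU$-orbits. We write $X_x=\sB\cdot\dot x\subset\Fl$.

An \emph{Iwahori--Whittaker complex} on $\Fl_I$ is a complex which is $\sU$-equivariant against the pullback of an Artin--Schreier local system by a generic character of the unipotent radical of $B^+$; see~\cite[\S3.2]{bgmrr}. The orbit $\sU\cdot\dot x$ carries a nonzero such complex if and only if $xW_I\subset\fW$, in which case we call the coset $xW_I$ \emph{relevant}. If $\lambda\in\overline A\cap\bX$ has stabilizer $W_I$, this means that $x\bullet\lambda$ is dominant.

\subsection{Some categories of even complexes}

An Iwahori--Whittaker complex, or a $\sB$-equivariant complex, is \emph{even} if its $*$-restriction and its $!$-restriction to each orbit have cohomology only in even degrees. We use the basic results of~\cite[\S2 and \S4.1]{jmw}; for the Iwahori--Whittaker case see~\cite[\S11]{rw-tilting} and~\cite{rw}. Even complexes form a Krull--Schmidt category. Up to even shifts, the indecomposable ones are indexed by the (relevant) cosets, via the orbit which is dense in their support, and they have rank one on that orbit.

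\begin{lem}
\label{lem:push}
\begin{enumerate}
\item
\label{it:even}
In both settings, $\pi_I^*$ and $\pi_{I*}$ preserve even complexes. If $\cE$ is even (and $xW_I$ is relevant, in the Iwahori--Whittaker case), then $(\pi_{I*}\cE)_x$ has a finite filtration, natural in $\cE$, whose subquotients are the spaces $\cE_y$ for $y\in xW_I$, up to even shifts.
\item
\label{it:split}
On Iwahori--Whittaker complexes, the unit $\id\to\pi_{I*}\pi_I^*$ has a retraction which is natural and compatible with shifts.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:even} The claim for $\pi_I^*$ follows from smoothness. The fiber $\pi_I^{-1}(\dot x)$ is paved by its intersections with the orbits. These are affine spaces indexed by $y\in xW_I$, and under our assumption $\cE$ is constant on each of them. Their contributions to compactly supported cohomology are even, so all connecting maps vanish, which gives the filtration. At an irrelevant coset the stalk is zero. Thus the $*$-restrictions of $\pi_{I*}\cE$ are even. The case of $!$-restrictions follows by Verdier duality, which only inverts the Artin--Schreier local system.

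\eqref{it:split} Since $\sP_I/\sB$ is a closed union of cells in an affine paving of $\Fl$, there is a class $c\in H^{2d_I}(\Fl,\bk)$ whose integral over $\sP_I/\sB$ is $1$. Consider the composition
\[
\underline{\bk}_{\Fl_I}\to\pi_{I*}\underline{\bk}_{\Fl}\xrightarrow{c}\pi_{I*}\underline{\bk}_{\Fl}[2d_I]\to\underline{\bk}_{\Fl_I},
\]
where the last map is the trace. It is the identity at the base point, hence everywhere since $\Fl_I$ is connected. We conclude using the projection formula.
\end{proof}

Let $\scT_I$ be the category whose objects are the even Iwahori--Whittaker complexes on $\Fl_I$, with morphism spaces
\[
\Hom_{\scT_I}(\cE,\cF)=\K\otimes_\bk\Hom^\bullet(\cE,\cF).
\]
We write $\scT$ for $\scT_\varnothing$. If $\cE$ is indecomposable as a complex, the finite-dimensional graded algebra $\End^\bullet(\cE)$ has a local degree-$0$ part, hence is local by~\cite[Theorem~3.1]{gg}. Restriction to the dense orbit shows that its residue field is $\bk$. Therefore $\scT_I$ is Krull--Schmidt, and in particular idempotent complete. Since $\pi_I^!=\pi_I^*[2d_I]$, the induced functors
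\[
\pi_{I*}:\scT\to\scT_I,\qquad \pi_I^*:\scT_I\to\scT
\]
are adjoint to each other on both sides.

\subsection{Convolution}
\label{ss:convolution}

Let $\scH$ be the category of even $\sB$-equivariant complexes on $\Fl$, with its usual (degree-$0$) morphisms. Let $\star$ be the convolution product, with unit $\delta$, and set
\[
C_I=\pi_I^*\pi_{I*}\delta=\underline{\bk}_{\sP_I/\sB},\qquad C_s=C_{\{s\}}.
\]
By base change, the functors $\pi_I^*$, $\pi_{I*}$, $\pi_I^!$ and their adjunction morphisms commute with convolution on the left. Hence $C_I$ is a coalgebra in $\scH$, and we have an isomorphism of comonads
\begin{equation}
\label{eqn:comonad}
\pi_I^*\pi_{I*}\cong(-)\star C_I,
\end{equation}
on $\sB$-equivariant complexes and on Iwahori--Whittaker complexes. In the same way, the monad $\pi_I^!\pi_{I*}$ makes $C_I[2d_I]$ an algebra.

Every object of $\scH$ is a direct summand of a sum of even shifts of objects $C_{s_1}\star\cdots\star C_{s_n}$. By Lemma~\ref{lem:push} and~\eqref{eqn:comonad}, it follows that $\scH$ is monoidal and acts on $\scT$ on the right, by functors which have left and right adjoints.

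Since $\pi_{I*}C_I$ is an even complex supported on a point, we have
\begin{equation}
\label{eqn:square}
C_I\star C_I\cong\bigoplus_{x\in W_I}C_I[-2\ell(x)].
\end{equation}

\begin{lem}
\label{lem:rigid}
Let $C$ be a coalgebra in the monoidal category $\Kb\scH$ whose underlying object is isomorphic to $C_I$. Then there is a unique isomorphism of coalgebras $C\simto C_I$.
\end{lem}

\begin{proof}
We can assume that $C=C_I$ as an object. The space $\Hom(C_I,C_I[n])=H^n_{\sB}(\sP_I/\sB)$ vanishes for $n<0$ and equals $\bk$ for $n=0$. By~\eqref{eqn:square}, $\Hom(C_I,C_I\star C_I)$ is therefore one-dimensional, and so is $\Hom(C_I,\delta)$. Thus the counit and the comultiplication of $C$ are those of $C_I$ multiplied by scalars $c$ and $c'$. The counit axiom gives $cc'=1$. It follows that $c\cdot\id$ is an isomorphism of coalgebras. No other scalar is compatible with the counits.
\end{proof}

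Consider the right $W$-module $\mathbf{M}=\mathrm{sgn}\otimes_{\Z[\Wf]}\Z[W]$, and set $N_x=1\otimes x$. The elements $N_x$ with $x\in\fW$ form a basis. For $\cE$ in $\scT$ we put
\[
[\cE]=\sum_{x\in\fW}\dim(\cE_x)\,N_x.
\]
By unitriangularity, these classes span $\mathbf{M}$. If $x\in\fW$, $s\in S$ and $xs\notin\fW$, then $xs=s'x$ for a reflection $s'\in\Wf$, so that $N_x(1+s)=0$. Lemma~\ref{lem:push}\eqref{it:even} therefore gives
\begin{equation}
\label{eqn:class}
[\cE\star C_s]=[\cE]\cdot(1+s).
\end{equation}

\subsection{Tilting modules}

The following theorem is due to Riche--Williamson; see~\cite[Theorems~7.4 and~8.9]{rw} and their proofs. Since it is phrased there in terms of Smith categories, we recall how their argument gives the form we need.

\begin{thm}
\label{thm:rw}
Let $\lambda\in\overline A\cap\bX$ have stabilizer $W_I$. There is a $\K$-linear equivalence $\Psi_\lambda:\scT_I\simto\Tilt_\lambda$ which sends the indecomposable object indexed by $xW_I$ to $T(x\bullet\lambda)$. The character of $\Psi_\lambda(\cE)$ is $\sum\dim(\cE_x)\,\chi(x\bullet\lambda)$, where the sum is over the relevant cosets $xW_I$.
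\end{thm}

\begin{proof}
Indecomposable tilting modules and their morphism spaces are compatible with field extensions, so we can work with the split form of $G$ over $\bk$.

Let $\Gr$ be the affine Grassmannian of $H$ in a variable $z$, with its points $L_\gamma$ for $\gamma\in\bX$. By the geometric Satake equivalence~\cite{mv} and~\cite[Theorem~3.9 and its proof]{bgmrr}, the highest weight category of $G$-modules is equivalent to that of Iwahori--Whittaker perverse sheaves on $\Gr$. A dominant weight $\nu$ corresponds to the orbit of $L_{\nu+\rho}$. By~\cite[Proposition~4.12 and its proof]{bgmrr}, the image of $T(\nu)$ becomes even after a shift which depends only on the connected component. We denote this even complex by $\cT_\nu$. Its stalk at $L_{\nu'+\rho}$ has dimension equal to the coefficient of $\chi(\nu')$ in the character of $T(\nu)$.

Let $\Gamma=\mathbb{G}_{\mathrm m}$ act on $\Gr$ by loop rotation, let $\varpi\subset\Gamma$ be the subgroup of order $p$, and let $i:\Gr^\varpi\to\Gr$ be the inclusion. Set $t=z^p$. By~\cite[\S4]{rw}, the connected components of $\Gr^\varpi$ are indexed by $\overline A\cap\bX$. The component indexed by $\lambda$ is $\Fl_I$, with $\dot x$ corresponding to $L_{x\bullet\lambda+\rho}$, and the fixed points in each Iwahori orbit form one $\sU$-orbit. The complexes $\cT_\nu$ admit $\Gamma$-equivariant structures by~\cite[\S5]{rw}. The even complexes on $\Gr^\varpi$ admit $\Gamma/\varpi$-equivariant structures, since their construction by convolution and pushforward can be done equivariantly.

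Write $H^\bullet_\Gamma(\mathrm{pt})=\bk[u]$, and for $\Gamma$-equivariant complexes set
\[
\oHom(\cE,\cF)=\Hom^\bullet_\Gamma(\cE,\cF)/(u-1).
\]
These $\Z/2$-graded spaces are the morphism spaces of a category. On graded $\bk[u]$-modules, the quotient by $u-1$ is exact and kills $u$-torsion modules. We make four observations.

(a) We have $\oHom(\cT_\nu,\cT_{\nu'})=\Hom(\cT_\nu,\cT_{\nu'})$, because $\Hom^\bullet(\cT_\nu,\cT_{\nu'})$ is concentrated in degree $0$.

(b) The functor $i^*$ is fully faithful for $\oHom$, and $i^!\cF\to i^*\cF$ is invertible for $\oHom$. Indeed, the stabilizers in $\Gamma$ of points outside $\Gr^\varpi$ are finite of order prime to $p$. So $u$ is nilpotent on the non-fixed locus of any finite-dimensional closed union of orbits. The cones of $\cF\to i_*i^*\cF$ and of $i^!\cF\to i^*\cF$ are thus killed by a power of $u$.

(c) For even complexes on $\Gr^\varpi$ we have $\oHom(\cE,\cF)\cong\Hom^\bullet(\cE,\cF)$, compatibly with composition. Indeed, write $H^\bullet_{\Gamma/\varpi}(\mathrm{pt})=\bk[u']$. By induction on the number of orbits, $\Hom^\bullet_{\Gamma/\varpi}(\cE,\cF)$ is free over $\bk[u']$, and both $\Hom^\bullet(\cE,\cF)$ and $\Hom^\bullet_\Gamma(\cE,\cF)$ are obtained from it by base change. As $u'$ maps to $pu=0$, both of our spaces are its quotient by $u'$.

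(d) Let $\cE_\nu$ be the indecomposable even complex attached to the orbit $O=\sU\cdot L_{\nu+\rho}$. Then $i^*\cT_\nu\cong\cE_\nu$ for $\oHom$. To see this, note that the $*$-restrictions of both objects to the orbits are even. So are their $!$-restrictions, once we use (b) to replace $i^*\cT_\nu$ by $i^!\cT_\nu$. The orbit $O$ is open in the union of the two supports. By the long exact sequences, as in~\cite[Corollary~2.9]{jmw}, an isomorphism over $O$ and its inverse lift to morphisms between the two objects. The two composites are not nilpotent. Both endomorphism algebras are local and finite-dimensional by (a), (b) and (c), so the composites are invertible.

These observations give the equivalence. Applying (d) to stalks at the $\Gamma$-fixed points $L_\gamma$ gives the character formula.
\end{proof}

The formula $\chi_\lambda(N_x)=\chi(x\bullet\lambda)$, for all $x\in W$, defines a linear map $\chi_\lambda$ on $\mathbf{M}$. If $x\in\fW$ and $xW_I$ is not relevant, then $x\bullet\lambda+\rho$ lies on a wall of the dominant chamber, so $\chi(x\bullet\lambda)=0$. By Theorem~\ref{thm:rw} and Lemma~\ref{lem:push}\eqref{it:even}, for $\cE$ in $\scT$ we deduce that
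\begin{equation}
\label{eqn:character}
\mathrm{ch}\,\Psi_\lambda(\pi_{I*}\cE)=\chi_\lambda([\cE]).
\end{equation}

\section{Comparison of singular blocks}
\label{sec:comparison}

\subsection{Rouquier complexes}

The results of this subsection are familiar from~\cite{rouquier} and~\cite[\S\S2--4]{ar}. We include proofs to make clear that they need no condition on $p$. For complexes over $\scH$, the symbol $[n]$ will still denote the shift of sheaves inside $\scH$.

For $s\in S$, consider the complexes
\[
D_s=(C_s\xrightarrow{\epsilon}\delta),\qquad D_s'=(\delta\xrightarrow{\eta}C_s[2]),
\]
where $\epsilon$ is the counit, $\eta$ is the unit, and $C_s$ and $C_s[2]$ are placed in degree $0$.

\begin{lem}
\label{lem:invertible}
The objects $D_s$ and $D'_s$ are mutually inverse in $\Kb\scH$.
\end{lem}

\begin{proof}
Either product has the form
\[
C_s\to(C_s\star C_s[2])\oplus\delta\to C_s[2].
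\]
The first map is a split monomorphism by the unit axiom for $C_s[2]$, and the second is a split epimorphism by the counit axiom for $C_s$. So the complex is homotopy equivalent to a single object in degree $0$. By~\eqref{eqn:square} and the Krull--Schmidt property, this object is $\delta$.
\end{proof}

For a bounded complex $M$ over $\scH$, we denote by $M_x$ the complex of vector spaces obtained by applying $(-)_x$ to each term. Restrictions are also taken termwise.

\begin{lem}
\label{lem:extension}
Let $Y\subset\Fl$ be a closed finite union of $\sB$-orbits, and let $Z\subset Y$ be an open union of orbits. Let $M,N$ be bounded complexes over $\scH$ whose terms are supported on $Y$. Assume that $M_x$ and $N_x$ are acyclic whenever $X_x\not\subset Z$, and that $M_{|Z}\cong N_{|Z}$. Then $M\cong N$ in $\Kb\scH$.
\end{lem}

\begin{proof}
Let $j_x:X_x\to Y$ be the inclusion. For even complexes $\cE,\cF$ on $Y$, the restriction map $\Hom(\cE,\cF)\to\Hom(\cE_{|Z},\cF_{|Z})$ is surjective. Its kernel has a natural finite filtration with subquotients $\Hom(j_x^*\cE,j_x^!\cF)$ for $X_x\subset Y\smallsetminus Z$; see~\cite[Proposition~2.6 and its proof]{jmw}.

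Even complexes on $X_x$ can be viewed as graded free modules of finite rank over the polynomial ring $H^\bullet_{\sB}(\mathrm{pt})$, and taking the stalk is reduction modulo the augmentation ideal. By the graded Nakayama lemma, $j_x^*M$ is contractible if $M_x$ is acyclic. So restriction to $Z$ induces a surjection on the total Hom complex from $M$ to $N$, with acyclic kernel. It is therefore bijective on homotopy classes of morphisms. The same holds for the pairs $(N,M)$, $(M,M)$ and $(N,N)$, and the claim follows.
\end{proof}

For $w\in W$, choose a reduced expression $w=s_1\cdots s_n$ and set
\[
D_w=D_{s_1}\star\cdots\star D_{s_n}.
\]
This object is invertible by Lemma~\ref{lem:invertible}.

\begin{lem}
\label{lem:standard}
The terms of $D_w$ are supported on $\overline{X_w}$, its restriction to $X_w$ is the constant sheaf placed in degree $0$, and $(D_w)_x$ is acyclic for $x\neq w$. In particular, up to isomorphism $D_w$ does not depend on the reduced expression.
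\end{lem}

\begin{proof}
The degree-$0$ term is the direct image of the constant sheaf on a Bott--Samelson resolution of $\overline{X_w}$. The other terms come from proper subexpressions, so they are supported on $\overline{X_w}\smallsetminus X_w$. This proves the first two claims.

We prove the third by induction on $n$, the case $n=0$ being clear. Write $s=s_n$, $v=ws$ and $M=D_v$. Up to a homological shift, $D_w$ is the cone of $M\star C_s\to M$. If $x\notin\{v,w\}$, then $M_x$ and $M_{xs}$ are acyclic. Hence so is $(M\star C_s)_x$ by Lemma~\ref{lem:push}\eqref{it:even}, and so is $(D_w)_x$. The map $(M\star C_s)_v\to M_v$ is given by restriction from the fiber of $\pi_{\{s\}}$ through $\dot v$ to the point $\dot v$. This fiber meets $\overline{X_v}$ only in $\dot v$, so the map is an isomorphism and $(D_w)_v$ is acyclic.

The last claim follows from Lemma~\ref{lem:extension}.
\end{proof}

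\subsection{Conjugation of the coalgebras \texorpdfstring{$C_I$}{CI}}

We say that a triple $(I,w,J)$ is \emph{admissible} if $W_Iw=wW_J$ and $w$ is the minimal element of this coset.

\begin{prop}
\label{prop:conjugation}
If $(I,w,J)$ is admissible, there is a unique isomorphism of coalgebras in $\Kb\scH$
\[
C_I\cong D_w\star C_J\star D_w^{-1}.
\]
\end{prop}

\begin{proof}
Conjugation by an invertible object is a monoidal functor, so the right-hand side is a coalgebra. By Lemma~\ref{lem:rigid}, it suffices to prove that $C_I\star D_w$ and $D_w\star C_J$ are isomorphic as objects.

Let $Z$ be the union of the orbits $X_x$ for $x\in W_Iw=wW_J$, and let $Y$ be its closure. Both $Z$ and $Y$ are stable under $\sP_I$ and are unions of fibers of $\pi_J$, and $Z$ is open in $Y$. So the terms of both complexes are supported on $Y$. We check the other assumptions of Lemma~\ref{lem:extension}.

By minimality of $w$ we have $\overline{X_w}\cap Z=X_w$, and the maps
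\[
\sP_I\times^{\sB}X_w\to Z,\qquad X_w\to\pi_J(Z)
\]
are isomorphisms. By Lemma~\ref{lem:standard} and base change, both complexes therefore restrict on $Z$ to the constant sheaf placed in degree $0$.

Now let $x\notin wW_J$. By Lemma~\ref{lem:push}\eqref{it:even}, the complex $(D_w\star C_J)_x$ is filtered by the complexes $(D_w)_y$ for $y\in xW_J$. These are acyclic, since $y\neq w$.

For the other product, let $\cE$ be in $\scH$. The stalk $(C_I\star\cE)_x$ is a cohomology group of the fiber of $\sP_I\times^{\sB}\Fl\to\Fl$ over $\dot x$, which is $\sP_I/\sB$. This fiber is paved by the subsets
\[
\{g\sB: g^{-1}\dot x\in X_y\},\qquad y\in W_Ix.
\]
They are the orbits of the stabilizer of $\dot x$ in $\sP_I$, whose image in the reductive quotient of $\sP_I$ is a Borel subgroup. So they are affine spaces. The piece indexed by $y$ contributes an even shift of $\cE_y$, naturally in $\cE$, and the connecting maps vanish by parity. Thus $(C_I\star D_w)_x$ is filtered by the complexes $(D_w)_y$ for $y\in W_Ix$, which are again acyclic.
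\end{proof}

\subsection{Complexes of functors}

The following lemma is a variant of the standard description of separable adjunctions by Kleisli categories; compare~\cite{balmer}. We omit associativity constraints from the notation.

\begin{lem}
\label{lem:kleisli}
Let $\fK$ be a $2$-category whose morphism categories are idempotent complete. Let $a:X\to Y$ and $a':X\to Y'$ be $1$-morphisms with left adjoints $b$ and $b'$, such that the units $\id_Y\to ab$ and $\id_{Y'}\to a'b'$ are split monomorphisms. Then an isomorphism of comonads $ba\cong b'a'$ determines, up to isomorphism, an invertible $1$-morphism $F:Y\to Y'$ such that $Fa\cong a'$. It is a retract of $a'b$, and its inverse is a retract of $ab'$.
\end{lem}

\begin{proof}
For an object $Z$ and $U,V$ in $\fK(Z,X)$, consider the bijection
\[
\kappa:\Hom(aU,aV)\cong\Hom(baU,V)\cong\Hom(b'a'U,V)\cong\Hom(a'U,a'V).
\]
Under the first identification, the identity of $aU$ corresponds to the counit of $ba$. The composition of $f:baU\to V$ and $g:baV\to V'$ corresponds to $g\circ ba(f)\circ\Delta U$, where $\Delta$ is the comultiplication of $ba$. The same holds for $a'$, so $\kappa$ respects identities and composition. It also commutes with precomposition by $1$-morphisms.

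Let $e\in\End(ab)$ be the idempotent defined by a retraction of the unit; its image is $\id_Y$. Any $P$ in $\fK(Z,Y)$ is the image of the idempotent $eP$ of $a(bP)$. Thus $\fK(Z,Y)$ is the idempotent completion of its full subcategory formed by the objects $aU$, and similarly for $Y'$. So $\kappa$ extends to an equivalence
\[
\kappa_Z:\fK(Z,Y)\simto\fK(Z,Y'),
\]
which sends the image of an idempotent $f\in\End(aU)$ to the image of $\kappa(f)$.

Set $F=\kappa_Y(\id_Y)\cong\im\kappa(e)$, a retract of $a'b$. For any $P$ in $\fK(Z,Y)$ we have
\begin{equation}
\label{eqn:kappa}
\kappa_Z(P)\cong\im\kappa(eP)=\im(\kappa(e)P)\cong FP.
\end{equation}
By symmetry, $F'=\kappa_{Y'}^{-1}(\id_{Y'})$ is a retract of $ab'$, and $\kappa_Z^{-1}(P')\cong F'P'$ for all $P'$ in $\fK(Z,Y')$. Hence $F'F\cong\kappa_Y^{-1}(F)\cong\id_Y$ and $FF'\cong\kappa_{Y'}(F')\cong\id_{Y'}$. Finally $Fa\cong\kappa_X(a)\cong a'$.
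\end{proof}

From now on, $\fK$ is the following $2$-category. Its objects are the essentially small, idempotent complete, additive $\K$-linear categories. For two such categories $\mathscr{A}$ and $\mathscr{B}$, let $\mathrm{Adj}(\mathscr{A},\mathscr{B})$ be the category of $\K$-linear functors from $\mathscr{A}$ to $\mathscr{B}$ which have both a left and a right adjoint. We set
\[
\fK(\mathscr{A},\mathscr{B})=\Kb\mathrm{Adj}(\mathscr{A},\mathscr{B}),
\]
and compose by taking total complexes. An idempotent endomorphism of a functor induces one of each adjoint, so $\mathrm{Adj}(\mathscr{A},\mathscr{B})$ is idempotent complete. By~\cite[Theorem~2.8]{bs}, so is $\fK(\mathscr{A},\mathscr{B})$.

To pass from tilting modules to all modules, recall that the natural functor $\Kb\Tilt_\lambda\to\Db\Rep_\lambda$ is an equivalence, as in any highest weight category.

\begin{lem}
\label{lem:exact}
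For $\Theta$ in $\mathrm{Adj}(\Tilt_\lambda,\Tilt_\mu)$, the induced functor $\Db\Rep_\lambda\to\Db\Rep_\mu$ is t-exact.
\end{lem}

\begin{proof}
Let $V$ be a finite-dimensional $G$-module, and let $\St_r$ be the $r$-th Steinberg module. For $r\gg0$, the weight $(p^r-1)\rho\pm\nu$ is dominant for every weight $\nu$ of $V$. Then $\St_r\otimes V$ and its dual have good filtrations, by the tensor identity and Kempf's vanishing theorem. Since tensor products of tilting modules are tilting, $\St_r^*\otimes\St_r\otimes V$ is tilting; see~\cite[Chap.~II.E]{jantzen}. This module has $V$ both as a submodule and as a quotient. So every object of a block is a submodule and a quotient of a tilting module in that block.

Considering the lowest and highest nonzero cohomology objects of a complex $M$, we deduce that
\begin{align*}
M\in D^{\geq0}&\iff\Hom(T,M[n])=0\text{ for all tilting $T$ and all $n<0$},\\
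M\in D^{\leq0}&\iff\Hom(M,T[n])=0\text{ for all tilting $T$ and all $n<0$}.
\end{align*}
The adjunctions for $\Theta$ extend to homotopy categories. The first condition is preserved by $\Theta$ because its left adjoint sends tilting modules to tilting modules. The second is preserved because its right adjoint does.
\end{proof}

\subsection{Statement}

We can now state the geometric form of our result. It applies whether or not the facets of types $I$ and $J$ contain weights. Let $\mathsf{R}_w$ be the complex of functors $(-)\star D_w$. By~\S\ref{ss:convolution} and Lemma~\ref{lem:invertible}, it is an invertible object of $\fK(\scT,\scT)$.

\begin{thm}
\label{thm:geometric}
Let $(I,w,J)$ be admissible. There is an invertible $1$-morphism $F_w:\scT_I\to\scT_J$ in $\fK$ such that
\[
F_w\circ\pi_{I*}\cong\pi_{J*}\circ\mathsf{R}_w.
\]
It is a direct summand of $\pi_{J*}\mathsf{R}_w\pi_I^*$, and its inverse is a direct summand of $\pi_{I*}\mathsf{R}_w^{-1}\pi_J^*$.
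\end{thm}

\subsection{Proof of Theorems~\ref{thm:geometric} and~\ref{thm:main}}
\label{ss:proofs}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:geometric}}]
We apply Lemma~\ref{lem:kleisli} to
\[
a=\pi_{I*},\qquad b=\pi_I^*,\qquad a'=\pi_{J*}\mathsf{R}_w,\qquad b'=\mathsf{R}_w^{-1}\pi_J^*.
\]
Here the adjunction between $\mathsf{R}_w^{-1}$ and $\mathsf{R}_w$ is induced by a duality between $D_w^{-1}$ and $D_w$ in $\Kb\scH$. Both units are split by Lemma~\ref{lem:push}\eqref{it:split}. By~\eqref{eqn:comonad}, the comonads $ba$ and $b'a'$ are given by right convolution with the coalgebras $C_I$ and $D_w\star C_J\star D_w^{-1}$. They are isomorphic by Proposition~\ref{prop:conjugation}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
Write $\lambda=y\bullet\lambda_0$ and $\mu=y'\bullet\mu_0$, where $\lambda_0,\mu_0\in\overline A$ have stabilizers $W_I$ and $W_J$. By assumption $yW_Iy^{-1}=y'W_Jy'^{-1}$, so that
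\[
W_Iy^{-1}y'=y^{-1}y'W_J.
\]
This coset does not depend on the choice of $y$ and $y'$. Let $w$ be its minimal element. Then $(I,w,J)$ is admissible, and $yw\bullet\mu_0=\mu$.

Using $\Psi_{\lambda_0}$ and $\Psi_{\mu_0}$, we view $F_w$ as an invertible $1$-morphism $\Tilt_\lambda\to\Tilt_\mu$ in $\fK$. By Lemma~\ref{lem:exact}, each functor in $\mathrm{Adj}(\Tilt_\lambda,\Tilt_\mu)$ extends to an exact functor $\Rep_\lambda\to\Rep_\mu$, namely the restriction to the hearts of the induced triangulated functor. This extension is additive, and it is compatible with morphisms of functors and with composition. Applying it termwise to $F_w$, to its inverse and to the homotopies, we obtain a bounded complex of exact functors $F_{\lambda,\mu}$ together with an inverse up to homotopy. These complexes induce inverse equivalences of the bounded homotopy categories. They preserve acyclic complexes, so they also induce inverse equivalences of the bounded derived categories.

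It remains to compute the induced map $f$ on characters. By~\eqref{eqn:class}, convolution with $D_s$ acts on classes in $\mathbf{M}$ as $(1+s)-1=s$. Hence $\mathsf{R}_w$ acts as $w$. By Theorem~\ref{thm:geometric} and~\eqref{eqn:character}, for $\cE$ in $\scT$ we have
\[
f\bigl(\chi_{\lambda_0}([\cE])\bigr)=\chi_{\mu_0}([\cE]\cdot w).
\]
The classes $[\cE]$ span $\mathbf{M}$, so this holds with $[\cE]$ replaced by $N_{xy}$, for any $x\in W$. We obtain
\[
f(\chi(x\bullet\lambda))=\chi(xyw\bullet\mu_0)=\chi(x\bullet\mu).\qedhere
\]
\end{proof}

\begin{rmk}
The assumption in Theorem~\ref{thm:main} is necessary. Suppose that $\chi(x\bullet\lambda)\mapsto\chi(x\bullet\mu)$ defines an isomorphism. Taking for $x$ a sufficiently dominant translation, and comparing $x$ with $xy$, we see that $y\bullet\lambda=\lambda$ if and only if $y\bullet\mu=\mu$.
\end{rmk}

\section{Applications}
\label{sec:applications}

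\subsection{Composition of the equivalences}

Let $d(\lambda,\mu)$ be the number of reflection hyperplanes of $W$ which strictly separate $\lambda$ from $\mu$. The next result is an analogue of the braid relations for the complexes of Chuang--Rouquier, which are due to Cautis--Kamnitzer~\cite{ck}.

\begin{prop}
Let $\lambda,\mu,\nu\in\bX$ have the same stabilizer, and assume that $d(\lambda,\nu)=d(\lambda,\mu)+d(\mu,\nu)$. Then $F_{\mu,\nu}\circ F_{\lambda,\mu}$ is homotopy equivalent to $F_{\lambda,\nu}$.
\end{prop}

\begin{proof}
Let $(I,w,J)$, $(J,w',K)$ and $(I,w'',K)$ be the admissible triples attached in~\S\ref{ss:proofs} to $(\lambda,\mu)$, $(\mu,\nu)$ and $(\lambda,\nu)$. The length $\ell(w)$ counts the hyperplanes which separate $A$ from $w\bullet A$. None of them belongs to a reflection in $W_I$, because $w$ is minimal in $W_Iw$. The hyperplanes of reflections outside $W_I$ contain neither $\lambda_0$ nor $w\bullet\mu_0$, so they separate the two alcoves if and only if they separate these two points. Hence $\ell(w)=d(\lambda,\mu)$, and similarly for $w'$ and $w''$.

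We have $ww'\in w''W_K$ and $\ell(ww')\leq\ell(w)+\ell(w')=\ell(w'')$. So $w''=ww'$, the lengths add, and $D_{w''}\cong D_w\star D_{w'}$ by Lemma~\ref{lem:standard}.

Now consider the three $1$-morphisms
\[
a=\pi_{I*},\qquad a'=\pi_{J*}\mathsf{R}_w,\qquad a''=\pi_{K*}\mathsf{R}_{w'}\mathsf{R}_w.
\]
Their comonads come from three coalgebras in $\Kb\scH$, any two of which are \emph{uniquely} isomorphic by Lemma~\ref{lem:rigid}. So the bijection $\kappa$ in the proof of Lemma~\ref{lem:kleisli} for the pair $(a,a'')$ is the composite of those for $(a,a')$ and $(a',a'')$. The pair $(a',a'')$ is obtained from $(\pi_{J*},\pi_{K*}\mathsf{R}_{w'})$ by precomposing with the invertible $1$-morphism $\mathsf{R}_w$, which does not change the equivalences $\kappa_Z$ up to isomorphism. By~\eqref{eqn:kappa}, we conclude that $F_{w''}\cong F_{w'}F_w$.
\end{proof}

\subsection{Finite-dimensional algebras}

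Let $J\subset K$, let $w_J$ and $w_K$ be the longest elements of $W_J$ and $W_K$, and set $I=w_KJw_K$. Let $\Lambda\subset W$ be a finite lower ideal for the Bruhat order such that $\Wf\Lambda W_K=\Lambda$. (Every finite subset of $W$ is contained in such an ideal.) For $\lambda\in\overline A\cap\bX$, let $T_{\Lambda,\lambda}$ be the direct sum of the modules $T(\nu)$ for the dominant weights $\nu\in\Lambda\bullet\lambda$.

\begin{cor}
If $\lambda,\mu\in\overline A\cap\bX$ have stabilizers $W_I$ and $W_J$, then the algebras $\End_G(T_{\Lambda,\lambda})$ and $\End_G(T_{\Lambda,\mu})$ are derived equivalent.
\end{cor}

\begin{proof}
The triple $(I,w,J)$ with $w=w_Kw_J$ is admissible. The subset $Y=\bigcup_{x\in\Lambda}X_x$ of $\Fl$ is closed, stable under $\sU$, and a union of fibers of $\pi_K$. Under $\Psi_\lambda$, the even complexes supported on $\pi_I(Y)$ correspond to the category $\mathrm{add}(T_{\Lambda,\lambda})$ of sums of summands of $T_{\Lambda,\lambda}$, and similarly for $\mu$.

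Since $w\in W_K$, the terms of $\mathsf{R}_w^{\pm1}$ preserve the property of being supported on $Y$. The subcategory $\Kb\mathrm{add}(T_{\Lambda,\lambda})$ is closed under direct summands in $\Kb\Tilt_\lambda$, and similarly for $\mu$. By the last sentence of Theorem~\ref{thm:geometric}, $F_w$ therefore restricts to an equivalence
\[
\Kb\mathrm{add}(T_{\Lambda,\lambda})\simto\Kb\mathrm{add}(T_{\Lambda,\mu}).
\]
These are the categories of perfect complexes over the two algebras, and we conclude by~\cite[Theorem~6.4]{rickard-morita}.
\end{proof}

\subsection{The number of derived equivalence classes}

By Theorem~\ref{thm:main}, the number of derived equivalence classes among the categories $\Rep_\lambda$ is at most the number of conjugacy classes of stabilizers. For instance, if $R$ is irreducible, simply laced and of rank at least $2$, then all reflections in $W$ are conjugate. So all blocks attached to weights lying on exactly one reflection hyperplane are derived equivalent.

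As another example, let $G$ be of type $E_8$ and $p\geq7$. Since $p$ is good, the roots $\alpha$ such that $p$ divides $\langle\lambda+\rho,\alpha^\vee\rangle$ form the root system of a Levi subgroup. After applying an element of $\Wf$, we can assume that this Levi subgroup is standard. Since $\bX=\Z R$, a translation in $W$ then makes $\lambda+\rho$ orthogonal to its coroots. The stabilizer of $\lambda$ is therefore conjugate to a parabolic subgroup of $\Wf$. There are $41$ conjugacy classes of such subgroups, hence at most $41$ derived equivalence classes of blocks, whereas $\overline A$ has $511$ facets.

\begin{thebibliography}{BGMRR}

\bibitem[AR]{ar}
P.~Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties II: Koszul duality and formality}, Duke Math. J. \textbf{165} (2016), 161--215.

\bibitem[Ba]{balmer}
P.~Balmer, \emph{Separability and triangulated categories}, Adv. Math. \textbf{226} (2011), 4352--4372.

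\bibitem[BS]{bs}
P.~Balmer and M.~Schlichting, \emph{Idempotent completion of triangulated categories}, J. Algebra \textbf{236} (2001), 819--834.

\bibitem[BGMRR]{bgmrr}
R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche and L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. \textbf{6} (2019), 707--735.

\bibitem[BMR]{bmr}
R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Singular localization and intertwining functors for reductive Lie algebras in prime characteristic}, Nagoya Math. J. \textbf{184} (2006), 1--55.

\bibitem[BR]{br}
R.~Bezrukavnikov and S.~Riche, \emph{Hecke action on the principal block}, Compos. Math. \textbf{158} (2022), 953--1019.

\bibitem[CK]{ck}
S.~Cautis and J.~Kamnitzer, \emph{Braiding via geometric Lie algebra actions}, Compos. Math. \textbf{148} (2012), 464--506.

\bibitem[CR]{cr}
J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. (2) \textbf{167} (2008), 245--298.

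\bibitem[Ci]{ciappara}
J.~Ciappara, \emph{Hecke category actions via Smith--Treumann theory}, Compos. Math. \textbf{159} (2023), 2089--2124.

\bibitem[GG]{gg}
R.~Gordon and E.~Green, \emph{Graded Artin algebras}, J. Algebra \textbf{76} (1982), 111--137.

\bibitem[Ja]{jantzen}
J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Math. Surveys Monogr. 107, Amer. Math. Soc., 2003.

\bibitem[JMW]{jmw}
D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014), 1169--1212.

\bibitem[MV]{mv}
I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) \textbf{166} (2007), 95--143.

\bibitem[Ri1]{rickard-morita}
J.~Rickard, \emph{Morita theory for derived categories}, J. London Math. Soc. (2) \textbf{39} (1989), 436--456.

\bibitem[Ri2]{rickard}
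J.~Rickard, \emph{Translation functors and equivalences of derived categories for blocks of algebraic groups}, in \emph{Finite-dimensional algebras and related topics (Ottawa, 1992)}, Kluwer, 1994, 255--264.

\bibitem[RW1]{rw-tilting}
S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque \textbf{397} (2018).

\bibitem[RW2]{rw}
S.~Riche and G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{136} (2022), 225--292.

\bibitem[Ro]{rouquier}
R.~Rouquier, \emph{Categorification of $\mathfrak{sl}_2$ and braid groups}, in \emph{Trends in representation theory of algebras and related topics}, Contemp. Math. 406, Amer. Math. Soc., 2006, 137--167.

\end{thebibliography}

\end{document}
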